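\documentclass[11pt, reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\G}{\mathsf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\alt}{\operatorname{alt}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}

\begin{document}

\title[A reflection principle and half-space Airy line ensembles]{A reflection principle for avoiding Brownian motions and a characterization of the half-space Airy line ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aggarwal and Huang proved that, up to an affine shift, the parabolic Airy line ensemble is the only Brownian Gibbsian line ensemble whose top curve approximates a parabola. We prove the corresponding theorem on the half-line. For every value of the boundary parameter, including the pinned limit, a line ensemble with the half-space Brownian Gibbs property whose top curve approximates a parabola is the half-space Airy line ensemble plus an independent constant. The proof rests on Byun's determinant for the square of the sum of the maximal minors of a matrix. It implies that the union of two independent families of avoiding Brownian motions with free ends keeps its law when the ends are conditioned to interlace, and this allows us to unfold a half-space ensemble into a full-space one. As applications, we obtain 1) tail triviality of the half-space Airy line ensembles and 2) a criterion that upgrades one-point convergence to convergence of a whole half-space ensemble.
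\end{abstract}

\maketitle

\section{Introduction}\label{section1}

Infinite families of nonintersecting random curves describe the edge of many models of random growth, polymers and tilings. Tightness and a resampling property can often be proved for such a model even when no formula for its joint distributions is available. One then needs a theorem that identifies the limit from this soft information. We begin with the theorem that does so on the whole line.

A \textit{line ensemble} on an interval is a random sequence $Y=(Y_1,Y_2,\ldots)$ of continuous functions with $Y_1>Y_2>\cdots$ in the interior of the interval. It has the \textit{Brownian Gibbs property} if the following holds for every $k$ and every compact subinterval $I$ of the interior. Given everything else, $Y_1,\ldots,Y_k$ on $I$ are independent standard Brownian bridges, conditioned to avoid each other and $Y_{k+1}$. Put
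\[
p(t)=2^{-1/2}t^2,\qquad \gamma=2^{-1/2}(3\pi/2)^{2/3}.
\]
Let $\mathcal{A}$ be the stationary Airy line ensemble. Corwin and Hammond \cite{CH} showed that the curves $S_i(t)=2^{-1/2}\mathcal{A}_i(t)-p(t)$ have the Brownian Gibbs property.

\begin{thm}[Aggarwal and Huang \cite{AH}]\label{taa}
Let $Y$ be a line ensemble on $\R$ with the Brownian Gibbs property. Suppose that for every $\varepsilon>0$ there is a $K$ such that
\[
\PP\big(|Y_1(t)+p(t)|\leq\varepsilon t^2+K\big)\geq1-\varepsilon\quad\text{for all }t\in\R.
\]
Then $Y$ has the law of $(S_i(t)+\fl t+\fc)_{i,t}$ for a pair of real random variables $(\fl,\fc)$ independent of $S$.
\end{thm}

Since $Y_1$ is continuous, the hypothesis holds whenever $Y_1(t)/p(t)\to-1$ in probability as $|t|\to\infty$.

In a half-space model the curves live on $[0,\infty)$, and their ends at time $0$ are not fixed. Let $W_n=\{z\in\R^n:z_1>\cdots>z_n\}$ and $\alt(z)=z_1-z_2+z_3-\cdots$. For $T>0$ and $a\in W_n$, run $n$ independent standard Brownian motions backward in time from $a$ at time $T$. Let $\K_a$ be their law on $[0,T]$, restricted, without normalization, to the event that no two of them meet. A \textit{floor} is a continuous function $f$ on $[0,T]$ with $f(T)<a_n$. For $\kappa\in\R$ define the probability measure
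\begin{equation}\label{eaa}
\G^{\kappa}_{a,f}(dx)\ \propto\ e^{-\kappa\alt(x(0))}\,\one\{x_n>f\}\,\K_a(dx).
\end{equation}
Equivalently, the $i$-th backward motion has drift $(-1)^i\kappa$. For $\kappa=0$ the ends are free.

For even $n$ there is also a \textit{pinned} measure $\G^{\infty}_{a,f}$. For each $i\leq n/2$, let $(x_{2i-1}+x_{2i})/\sqrt2$ be a backward Brownian motion and let $(x_{2i-1}-x_{2i})/\sqrt2$ be a three-dimensional Bessel bridge that vanishes at time $0$. Take these $n$ processes independent with $x(T)=a$. Then condition on $x_{2i}>x_{2i+1}$ on $[0,T]$ for all $i$, where $x_{n+1}=f$.

Let $L$ be a line ensemble on $[0,\infty)$, and let $\mathcal{F}_{n,T}$ be generated by the $L_i(t)$ with $i>n$ or $t\geq T$. For $\kappa\in(-\infty,\infty]$, we call $L$ \textit{$\kappa$-Gibbs} if, for all even $n$ and all $T>0$, the conditional law of $L_1,\ldots,L_n$ on $[0,T]$ given $\mathcal{F}_{n,T}$ is $\G^\kappa_{a,f}$ with $a=(L_i(T))_{i\leq n}$ and $f=L_{n+1}$. Such an ensemble has the Brownian Gibbs property on $(0,\infty)$.

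The basic examples are the \textit{half-space Airy line ensembles}. They were constructed from Pfaffian formulas by Dimitrov and Yang \cite{DY} for finite $\kappa$, and by Dimitrov, Serio and Yang \cite{DSY} in the pinned case.\footnote{Our $\kappa$ is a constant multiple of the parameter $\varpi$ of \cite{DY}. Theorem \ref{tab} is used only to name the law that appears in Theorem \ref{tac}.}

\begin{thm}[\cite{DY,DSY}]\label{tab}
For each $\kappa\in(-\infty,\infty]$, the parabolic half-space Airy line ensemble $S^\kappa$ is $\kappa$-Gibbs. As $t\to\infty$, the sequence $(S_i^\kappa(t)+p(t))_{i\geq1}$ converges in law to $(S_i(0))_{i\geq1}$.
\end{thm}

Das and Serio \cite{DS} proved that the half-space KPZ line ensemble is tight in the critical and supercritical regimes. They also showed that its subsequential limits approximate a parabola and have Gibbs properties of the two kinds above. Identifying limits of this sort calls for an answer to the following question, which to our knowledge has remained open for every $\kappa$.
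\begin{itemize}
\item Does the analogue of Theorem \ref{taa} hold in the half-space? That is, do the Gibbs property and the parabolic shape of the top curve single out $S^\kappa$?
\end{itemize}

Our main theorem says that they do.

\begin{thm}\label{tac}
Let $\kappa\in(-\infty,\infty]$, and let $L$ be a $\kappa$-Gibbs line ensemble such that
\begin{equation}\label{eab}
L_1(t)/p(t)\to-1\quad\text{in probability as }t\to\infty.
\end{equation}
Then $\fc=\lim_{k\to\infty}(L_k(0)+\gamma k^{2/3})$ exists almost surely, $L-\fc$ is independent of $\fc$, and the law of $L-\fc$ depends only on $\kappa$. Consequently, $L$ has the law of $S^\kappa+\fc'$ for a real random variable $\fc'$ independent of $S^\kappa$.
\end{thm}

In contrast with Theorem \ref{taa}, no linear term can occur. A parabola of any other curvature is covered by Brownian scaling, which also rescales $\kappa$.

We do not repeat the analysis of \cite{AH} near a boundary. Instead we reduce Theorem \ref{tac} to Theorem \ref{taa} using an idea of Byun \cite{B}. He showed that the square of the number of nonintersecting path families with free ends counts path families with fixed ends in an almost symmetrized graph. In the Brownian setting, the two halves of that graph are joined by an interlacing step, which can be moved out of the way with Warren's interlaced Brownian motions \cite{W}. At a single time, and for classical weights, superpositions of two orthogonal ensembles were related to unitary ones by Forrester and Rains \cite{FR} and by Baik and Rains \cite{BR}. Here it is essential that Byun's identity holds for arbitrary starting points and floors, because we apply it to boundary data about which almost nothing is known.

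The remaining sections have the following contents.
\begin{itemize}
\item In Section \ref{section2}, we recall the results of Byun and Warren. We prove the reflection principle (Theorem \ref{tbc}) and use it to unfold a free boundary (Proposition \ref{tbe}).
\item In Section \ref{section3}, we show that changing $\kappa$ to $0$ moves each curve by a bounded number of indices (Proposition \ref{tcb}).
\item In Section \ref{section4}, we combine these results with Theorem \ref{taa} to locate the deep curves of $L$ (Theorem \ref{tde}).
\item In Section \ref{section5}, we deduce Theorem \ref{tac} and give the two applications.
\end{itemize}

\section{Sums of minors and a reflection principle for avoiding Brownian motions}\label{section2}

For two random families of curves, we write $\xi\preceq\eta$ if they can be coupled so that $\xi_i(t)\leq\eta_i(t)$ for all $i$ and $t$. This relation is transitive and is preserved by weak limits. For a family $x$, put
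\[
h_x(t,v)=\#\{i:x_i(t)>v\}.
\]

A Brownian path almost surely does not touch a given continuous curve without crossing it, provided that the two are apart at any fixed end of the path. Hence all our avoidance events have null boundary. In particular, for even $n$,
\begin{equation}\label{eba}
\G^\kappa_{a,f}\to\G^\infty_{a,f}\quad\text{weakly as }\kappa\to\infty.
\end{equation}
Indeed, for a single pair without a floor, the tilt in \eqref{eaa} does not affect the sum. It forces the difference at time $0$ to tend to $0$, and given this value the normalized difference is a Bessel bridge. The remaining conditioning is on a continuity set of positive probability.

The next lemma is a routine variant of the monotone couplings of \cite{CH}. Let $\psi$ be positive and log-concave on $(0,\infty)$, and let $\alpha_i\in\R$. With $x_{n+1}=f$ and a continuous ceiling $g$, consider the probability measure proportional to
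\begin{equation}\label{ebb}
\prod_{i=1}^n e^{\alpha_ix_i(0)}\psi\big(x_i(0)-x_{i+1}(0)\big)\cdot\one\{g>x_1,\ x_n>f\}\,\K_a(dx).
\end{equation}
We allow $g=\infty$, and we allow $f=-\infty$ when $\psi=1$.

\begin{lem}\label{tba}
The measure \eqref{ebb} is increasing in $(a,f,g)$ with respect to $\preceq$. The law of avoiding Brownian bridges from $z$ to $a$ between $f$ and $g$ is increasing in $(z,a,f,g)$. The measure $\G^\infty_{a,f}$ is increasing in $(a,f)$.
\end{lem}
\begin{proof}
Impose the ordering only on a dyadic grid of times. Regard the density of the grid values as a function of these values and of the boundary data together. It is a product of functions of one variable and of log-concave functions of a difference of two variables, so it is log-supermodular. Holley's inequality for densities \cite{KR} gives the monotonicity. Refining the grid gives the first two statements, and \eqref{eba} gives the third.
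\end{proof}

We now recall Byun's formula, which he derived from Okada's Pfaffian \cite{O} by adding a symmetric matrix of rank one to a skew-symmetric matrix.

\begin{thm}[Theorem 2.4 in \cite{B}]\label{tbb}
Let $Z$ be an $n\times m$ matrix with $n\leq m$. Let $U$ be the $m\times m$ matrix with entries $2$ above the diagonal, $1$ on it and $0$ below it. Then the square of the sum of all $n\times n$ minors of $Z$ is $\det[ZUZ^{\mathsf T}]$.
\end{thm}

Its probabilistic form is the following.

\begin{thm}[Reflection principle]\label{tbc}
Let $V$ and $V'$ be independent with law $\G^0_{a,f}$, where $a\in W_n$. The event
\begin{equation}\label{ebc}
V_1(0)>V'_1(0)>V_2(0)>V'_2(0)>\cdots>V_n(0)>V'_n(0)
\end{equation}
has probability $2^{-n}$, and it is independent of the process $h_V+h_{V'}$.
\end{thm}
\begin{proof}
Fix times $t_1,\ldots,t_r\in[0,T]$ and measurable functions $g_l:\R\to[0,1]$. Put $F(x)=\prod_{l}\prod_i g_l(x_i(t_l))$. For a backward Brownian motion $B$ with $B(T)=a_i$, define $\varphi_i\in L^1(\R)$ by
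\[
\varphi_i(z)\,dz=\E\Big[\prod_l g_l(B(t_l));\ B>f,\ B(0)\in dz\Big].
\]
Exchanging two paths after they meet changes neither $F$ nor the event that all paths stay above $f$. The Karlin--McGregor argument \cite{KM} therefore gives, for $z\in W_n$,
\begin{equation}\label{ebd}
\int F(x)\one\{x_n>f,\ x(0)\in dz\}\,\K_a(dx)=\det[\varphi_i(z_j)]\,dz.
\end{equation}

Cut $\R$ into intervals $I_1>\cdots>I_m$ and apply Theorem \ref{tbb} to $Z_{i,q}=\int_{I_q}\varphi_i$. The sum of the minors is the integral of $\det[\varphi_i(z_j)]$ over those $z\in W_n$ whose coordinates lie in distinct intervals. Refine the partition so that $\max_{i,q}Z_{i,q}\to0$. We obtain\footnote{This continuous identity is also known for iterated integrals of a path; see \cite{CDS}.}
\[
\Big(\int_{W_n}\det[\varphi_i(z_j)]\,dz\Big)^2=\det\Big[2\iint_{z>z'}\varphi_i(z)\varphi_j(z')\,dz\,dz'\Big].
\]
By the Cauchy--Binet formula, the right side equals
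\[
2^n\int_{W_n}\int_{W_n}\det[\varphi_i(z_j)]\,\det[\one\{z_i>z_j'\}]\,\det[\varphi_i(z'_j)]\,dz\,dz'.
\]
Almost everywhere, the middle determinant is the indicator of $z_1>z_1'>\cdots>z_n>z_n'$. Writing $\mathcal I$ for the event \eqref{ebc} and using \eqref{ebd}, we get
\[
\E[F(V)F(V')]=2^n\,\E[F(V)F(V');\mathcal I].
\]
The choice $F=1$ gives $\PP(\mathcal I)=2^{-n}$. The expectations of the products $F(V)F(V')$ determine the law of the union of the two families at the times $t_l$, so this law is unchanged by conditioning on $\mathcal I$.
\end{proof}

Next we recall Warren's duality. For $b\in W_{n-1}$ and $a\in W_n$, write $b\prec a$ if $a_{j+1}<b_j<a_j$ for all $j$. In \cite[Section 2]{W}, Warren considers two processes of interlacing families $x=(x_1,\ldots,x_n)$ and $y=(y_1,\ldots,y_{n-1})$. In one, $y$ is reflected off $x$, and in the other, $x$ is reflected off $y$. Each is killed when two of its unreflected paths meet. He shows that their transition densities are transposes of each other. Multiplying these densities along a grid of times and fixing $x(T)$ gives the following statement.

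\begin{thm}[Warren \cite{W}]\label{tbd}
For $a\in W_n$, the following two descriptions define the same measure $\Q_a$ on pairs $(x,y)$ of families of curves on $[0,T]$.
\begin{enumerate}
\item[(Q1)] The family $x$ is distributed as $\K_a$, and $y(0)$ as Lebesgue measure on $\{z\prec x(0)\}$. Given these, the $y_j$ are independent, and $y_j$ is a Brownian motion run forward in time and reflected off $x_j$ and $x_{j+1}$.
\item[(Q2)] The point $y(T)=b$ is distributed as Lebesgue measure on $\{b\prec a\}$, and $y$ as $\K_b$. Given $y$, the $x_j$ are independent, and $x_j$ is a Brownian motion run backward from $a_j$ and reflected off $y_{j-1}$ and $y_j$. Here $y_0=\infty$ and $y_n=-\infty$.
\end{enumerate}
\end{thm}

Together, Theorems \ref{tbc} and \ref{tbd} turn two copies of a free boundary ensemble into one ensemble without a boundary.

\begin{prop}\label{tbe}
Let $V,V'$ be as in Theorem \ref{tbc}, with $n\geq5$. They can be coupled with curves $Y_1>\cdots>Y_{n-1}$ on $[-T,T]$ so that the following hold for $t\in[0,T]$ and $v\in\R$.
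\begin{enumerate}
\item[(a)] The top $n-2$ curves of $Y$ have the Brownian Gibbs property.
\item[(b)] $0\leq h_V(t,v)+h_{V'}(t,v)-h_Y(t,v)-h_Y(-t,v)\leq2$.
\item[(c)] $\PP(Y_i(\pm t)\leq v)^2\leq\PP(V_{2i+1}(t)\leq v)$ whenever $2i+1\leq n$.
\item[(d)] $\PP(Y_2(\pm t)>v)^2\leq\PP(Y_1(t)>v,\ Y_1(-t)>v)$.
\end{enumerate}
The same is true if $(a,f)$ is random and $V,V'$ are conditionally independent given $(a,f)$.
\end{prop}
\begin{proof}
Let $(X^+,X^-)$ have the law of $(V,V')$ conditioned on \eqref{ebc}. By Theorem \ref{tbc}, we may couple the two pairs so that $h_{X^+}+h_{X^-}=h_V+h_{V'}$. Construct $y$ as in (Q1), with $x=X^+$ and $y(0)=(X^-_j(0))_{j<n}$. For $j<n$ and $t\in[0,T]$, set
\[
Y_j(t)=y_j(t),\qquad Y_j(-t)=X^-_j(t).
\]
Since $X^+_{j+1}\leq y_j\leq X^+_j$, and only one curve of $X^-$ has been dropped, (b) holds.

For (a), let $a'=(a_1,\ldots,a_{n-1})$, and disintegrate $\K_{a'}=\int\K_{z,a'}\,dz$ according to the position $z$ at time $0$. The joint law of $(X^+,y,X^-)$ is proportional to
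\[
\Q_a(dX^+,dy)\ \K_{y(0),a'}(dX_1^-\cdots dX^-_{n-1})\ \K_{a_n}(dX_n^-),
\]
restricted to the event
\[
X_n^+>f,\qquad f<X_n^-<X^-_{n-1},\qquad X_n^-(0)<X_n^+(0).
\]
By (Q2), the conditional law of $X_n^+$ given $y$ depends only on $y_{n-1}$. Integrating out $X^+$ and $X^-_n$ therefore produces a weight that depends only on the curve $Y_{n-1}$. The remaining factor $\K_b(dy)\K_{y(0),a'}$ is the measure of $n-1$ avoiding Brownian paths on $[-T,T]$ from $a'$ to $b$. This proves (a).

For (c) and (d), condition on $\mathcal D=(a,f,X^+(0),X^-(0))$. Then $X^+$ and $X^-$ are independent families of avoiding bridges. By Lemma \ref{tba} and the interlacing at time $0$, conditionally on $\mathcal D$,
\begin{equation}\label{ebe}
X^-\preceq X^+,\qquad (X^+_{i+1})_{i<n}\preceq(X^-_i)_{i<n}.
\end{equation}
In the second comparison, $X_1^+$ is treated as a ceiling and $X_n^-$ as a floor. Conditional independence, \eqref{ebe} and Jensen's inequality give
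\begin{align*}
\PP(X^+_{i+1}(t)\leq v)^2&\leq\PP(X^+_{i+1}(t)\leq v,\ X^-_{i+1}(t)\leq v),\\
\PP(X^-_2(t)>v)^2&\leq\PP(X^+_2(t)>v,\ X^-_2(t)>v),\\
\PP(X^+_2(t)>v)^2&\leq\PP(X^+_2(t)>v,\ X^-_1(t)>v).
\end{align*}
The event on the right of the first line implies $h_V(t,v)\leq2i$. Also $Y_i(t)\geq X^+_{i+1}(t)$, and $Y_i(-t)$ stochastically dominates $X^+_{i+1}(t)$. This proves (c). The other two lines prove (d), because $y_2\leq X_2^+\leq y_1$. All of these arguments apply equally to random $(a,f)$.
\end{proof}

\section{Comparison of ensembles with different boundary parameters}\label{section3}

The reflection principle applies only to $\kappa=0$. To reach other values, we show that the ensembles with parameters $\kappa$ and $0$ can both be made to interlace with a third one. Identity \eqref{ecb} below is a continuous form of the commutation of two Pieri operators, which is behind the treatment of the boundary parameter in \cite{BR}.

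For a function $\phi$ on $[0,T]$ and an independent standard Brownian motion $B$, put
\begin{equation}\label{eca}
R_T[\phi](t)=\sup_{t\leq s\leq T}\big(\phi(s)+B(t)-B(s)\big).
\end{equation}

\begin{lem}\label{tca}
Let $\kappa\in\R$, $\sigma,\sigma'\in\{0,\kappa\}$, $n\geq6$ and $a\in W_n$. Let $\xi$ have law $\G^\sigma_{a,f}$, and let $\eta$ have law $\G^{\sigma'}_{(a_5,\ldots,a_n),f}$. Then
\[
(\eta_{i+1})_{i\leq n-5}\preceq(\xi_i)_{i\leq n-5}.
\]
If $\sigma=\kappa$, then also $\eta_1\preceq R_T[\xi_1]$.
\end{lem}
\begin{proof}
Put $\psi(d)=2\sinh(\kappa d/2)/\kappa$, with $\psi(d)=d$ if $\kappa=0$. This function is log-concave. Let $\Theta_{a,f}$ be the measure \eqref{ebb} with this $\psi$, with $\alpha_1=-\kappa/2$, with $\alpha_i=0$ for $i>1$, and with no ceiling. Let $\theta$ have law $\Theta_{(a_1,\ldots,a_{n-2}),f}$. We will compare both $\xi$ and $\eta$ with $\theta$.

Let $(\sigma,\lambda)$ be $(\kappa,0)$ or $(0,-\kappa)$. Add $\lambda(T-t)$ to all curves under $\Q_a$, and then multiply the measure by $\exp(-\sigma\alt(y(0))-\lambda\sum_jy_j(0))$. Call the result $\Q^\sigma_a$. By the Cameron--Martin formula, Theorem \ref{tbd} takes the following form.
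\begin{itemize}
\item In (Q2), given $y(T)=b$, the family $y$ is distributed proportionally to $e^{-\sigma\alt(y(0))}\K_b$.
\item In (Q1), the measure $\K_a$ is multiplied by a constant and by $\exp(\lambda\sum_jx_j(0))$, and $y_j(0)$ carries the weight $e^{((-1)^j\sigma-\lambda)u}\,du$.
\item In both descriptions the reflected motions acquire a constant drift, which is zero if $\lambda=0$.
\end{itemize}
Since $\int_{z'}^{z}e^{\pm\kappa u}du=e^{\pm\kappa(z+z')/2}\psi(z-z')$, in both cases we have
\begin{multline}\label{ecb}
e^{\lambda(z_1+\cdots+z_{m+1})}\prod_{j=1}^m\int_{z_{j+1}}^{z_j}e^{((-1)^j\sigma-\lambda)u}\,du\\
=e^{-\kappa z_1/2}\,e^{\pm\kappa z_{m+1}/2}\prod_{j=1}^m\psi(z_j-z_{j+1}),
\end{multline}
where the sign depends only on the case and on $m$.

\textit{Step 1: $\theta$ lies below $\xi$ after a shift of index.} Restrict $\Q_a^\sigma$ to $\{y_{n-1}>f\}$ and normalize. By (Q2), the law of $y$ given $y(T)=b$ is $\G^\sigma_{b,f}$. Since $b_i<a_i$ and $f<\xi_n$, Lemma \ref{tba} gives $y\preceq(\xi_i)_{i<n}$.

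In (Q1), integrating out $y_{n-1}$ produces a weight that depends only on $x_{n-1}$ and $x_n$. By \eqref{ecb} with $m=n-2$, the conditional law of $(x_i)_{i\leq n-2}$ given these two curves is $\Theta_{(a_1,\ldots,a_{n-2}),x_{n-1}}$. As $x_{n-1}\geq y_{n-1}>f$, we get $\theta\preceq(x_i)_{i\leq n-2}$. Because $x_{i+1}\leq y_i$, it follows that
\begin{equation}\label{ecc}
(\theta_{i+1})_{i\leq n-3}\preceq(\xi_i)_{i\leq n-3}.
\end{equation}
If $(\sigma,\lambda)=(\kappa,0)$, then (Q2) and Skorokhod's formula give
\[
x_1(t)=\max\big(a_1+B(t)-B(T),\ R_T[y_1](t)\big).
\]
Since $y_1\preceq\xi_1$ and $\xi_1(T)=a_1$, we conclude that $\theta_1\preceq R_T[\xi_1]$.

\textit{Step 2: $\eta$ lies below $\theta$.} Put $m=n-2$. Multiply $\Q^{\sigma'}_{(a_1,\ldots,a_m)}$ by
\[
\one\{x_m>f\}\,\psi(x_m(0)-f(0))\,e^{\mp\kappa x_m(0)/2}
\]
and normalize. The sign is chosen to cancel the one in \eqref{ecb} for $m-1$ factors. By (Q1), $x$ has the law of $\theta$.

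By (Q2), integrating out $x$ produces a weight that depends only on $y_{m-1}$. So, given this curve and $y(T)=b$, the family $(y_i)_{i\leq n-4}$ has law $\G^{\sigma'}_{(b_1,\ldots,b_{n-4}),y_{m-1}}$. We have $b_i>a_{i+4}$ and $y_{m-1}\geq x_m>f$. Lemma \ref{tba} and $y_i\leq x_i$ now give $\eta\preceq(\theta_i)_{i\leq n-4}$. Together with Step 1, this proves both assertions.
\end{proof}

\begin{prop}\label{tcb}
Let $\kappa\in(-\infty,\infty]$, let $n\geq10$ be even, and let $a\in W_n$. Let $\xi$ have law $\G^\kappa_{a,f}$, and let $V$ have law $\G^0_{(a_5,\ldots,a_n),f}$. Then
\[
(V_{i+1})_{i\leq n-5}\preceq(\xi_i)_{i\leq n-5},\qquad(\xi_{i+9})_{i\leq n-9}\preceq(V_i)_{i\leq n-9},\qquad V_1\preceq R_T[\xi_1].
\]
\end{prop}
\begin{proof}
By \eqref{eba}, we may assume that $\kappa$ is finite. The first and third relations are Lemma \ref{tca} with $(\sigma,\sigma')=(\kappa,0)$.

Let $\zeta$ have law $\G^\kappa_{(a_9,\ldots,a_n),f}$. Lemma \ref{tca}, applied to $(a_5,\ldots,a_n)$ with $(\sigma,\sigma')=(0,\kappa)$, gives $(\zeta_{i+1})_{i\leq n-9}\preceq(V_i)_{i\leq n-9}$. Given $\xi_1,\ldots,\xi_8$, the family $(\xi_{i+8})_{i\leq n-8}$ has the law of $\zeta$ with the added ceiling $\xi_8$. Hence it lies below $\zeta$ by Lemma \ref{tba}, and the second relation follows.
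\end{proof}

\section{Rigidity of half-space line ensembles}\label{section4}

The goal of this section is Theorem \ref{tde}. We first collect four lemmas on Brownian Gibbsian ensembles. Arguments of this kind go back to \cite{CH}, and we include proofs of the exact forms that we need. Below, $\|\cdot\|$ is the $L^8$ norm.

\begin{lem}\label{tda}
Let $A\geq1$. Suppose that the top $k$ curves of $Y$ have the Brownian Gibbs property on $[-A-2,A+2]$, and put $G=Y_1+\cdots+Y_k$. Let $E$ be an event such that $\|G(s)\one_E\|\leq M$ for $s=\pm(A+1)$ and $s=\pm(A+2)$. Then
\[
\|(G(t')-G(t))\one_E\|\leq C_A(M+\sqrt k)\sqrt{t'-t}\qquad(-A\leq t<t'\leq A).
\]
\end{lem}
\begin{proof}
For a triple of times $q<r<s$, let $D$ be $G(r)$ minus the linear interpolation of $G(q)$ and $G(s)$ at $r$. Removing the floor $Y_{k+1}$ on $[q,s]$ lowers the curves. Without a floor, the conditioning involves only differences of curves, so $G$ is a Brownian bridge of variance $k$ per unit time. Hence the negative part of $D$ satisfies
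\[
\|D_-\|\leq C\sqrt{k\min(r-q,s-r)}.
\]
The triples $(-A-1,t,A+1)$ and $(-A-2,-A-1,t)$ bound $G(t)$ from below and from above. They give $\|G(t)\one_E\|\leq C_A(M+\sqrt k)$ for $|t|\leq A$. The triples $(-A-1,t,t')$ and $(t,t',A+1)$ then bound $G(t')-G(t)$ and $G(t)-G(t')$, respectively, by
\[
C_A(t'-t)\big(|G(t)|+|G(t')|+|G(-A-1)|+|G(A+1)|\big)+C_AD_-.\qedhere
\]
\end{proof}

\begin{lem}\label{tdb}
Let $Y^N$ be finite line ensembles. Suppose that, for each $k$ and each compact interval, the top $k$ curves of $Y^N$ have the Brownian Gibbs property on that interval for all large $N$. If $(Y_i^N(t))_N$ is tight for all $i$ and $t$, then $(Y^N)_N$ is tight for locally uniform convergence, and every limit has the Brownian Gibbs property on $\R$.
\end{lem}
\begin{proof}
Tightness follows from Lemma \ref{tda} and Kolmogorov's criterion, with $E$ the event that $|G|\leq M$ at the four times in that lemma. The law of avoiding bridges is weakly continuous in the endpoints and the floor when these are strictly ordered. It therefore suffices to show that, in any limit, $Y_k(t)>Y_{k+1}(t)$ almost surely for each fixed $k$ and $t$.

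Let $G=Y^N_1+\cdots+Y^N_k$ and $D=G(t)-\frac12(G(t-1)+G(t+1))$. Let $\tau(s)=(1-|s-t|)_+$. Condition on the curves $Y^N_j-D\tau/k$ for $j\leq k$ and on all lower curves. By the Gibbs property, $D$ is then a centered Gaussian of variance $k/2$ conditioned to exceed some value $D_0$. Moreover,
\[
Y^N_k(t)-Y^N_{k+1}(t)\geq(D-D_0)/k.
\]
On $[-M,M]$, the conditional density of $D$ is bounded by a constant $C_{k,M}$. Hence the gap is less than $\delta$ with probability at most $C_{k,M}k\delta+\PP(|D|>M)$. Since $D$ is tight, the claim follows.
\end{proof}

Put $H(u)=(u_+/\gamma)^{3/2}$.

\begin{lem}\label{tdc}
Almost surely there is a $C$ such that, for all $t,u\in\R$,
\[
\big|h_S(t,-p(t)-u)-H(u)\big|\leq C(1+|t|+|u|)^{1/4},\qquad S_1(t)+p(t)\leq C(1+|t|).
\]
\end{lem}
\begin{proof}
The curves $\bar S_k=S_k+p$ are jointly stationary. Put $N(t,u)=h_{\bar S}(t,-u)$. At a fixed time the points $\bar S_k(t)$ form a rescaled Airy point process, so $N(t,u)$ is a sum of independent Bernoulli variables. For $u\geq0$, it has mean $H(u)+O(1)$ and variance $O(\log(2+u))$ \cite{So}.

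Bernstein's inequality and the upper tail of the Tracy--Widom law give $\|\bar S_k(0)\|\leq Ck^{2/3}$. By Lemma \ref{tda} and Kolmogorov's criterion, the H\"older-$\frac14$ seminorm of $\bar S_k$ on $[0,1]$ has $L^8$ norm at most $Ck^{5/3}$. Stationarity and the Borel--Cantelli lemma now give the second estimate. They also show that, almost surely, the seminorm of $\bar S_k$ on $[j,j+1]$ is $O(k^2(1+|j|))$ uniformly in $k$ and $j\in\mathbb{Z}$.

For an integer $m$, place a grid on $[-m,m]\times[0,m+1]$ with mesh $m^{-28}$ in $t$ and $m^{-1}$ in $u$. By Bernstein's inequality, almost surely $|N-H|\leq m^{1/4}$ on this grid for all large $m$. In particular, $N<m^2$ on the grid. Between consecutive grid times, each of the top $m^2$ curves moves by $O(m^{-2})$. Also, $H$ changes by $O(1)$ over one grid step. Thus $|N-H|\leq m^{1/4}+O(1)$ on all of $[-m,m]\times[0,m]$. For $u<0$, use $N(t,u)\leq N(t,0)$.
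\end{proof}

For the rest of this section, $L$ satisfies the hypotheses of Theorem \ref{tac}. Let $R=R_\infty[L_1]$ be defined by \eqref{eca}, with the supremum taken over all $s\geq t$.

\begin{lem}\label{tdd}
(a) For each $k$, we have $L_k(t)/p(t)\to-1$ in probability as $t\to\infty$.

(b) Almost surely $R(t)<\infty$ for all $t$. For each $\varepsilon>0$, we have $\PP(R(t)>-(1-\varepsilon)p(t))\to0$ as $t\to\infty$.
\end{lem}
\begin{proof}
We use the strong Gibbs property \cite[Lemma 2.5]{CH}. It permits resampling between two random times when these times can be recognized from the part of the ensemble that is not resampled.

(a) Only a lower bound for $L_{k+1}$, $k\geq1$, is needed. Fix $\delta\in(0,1)$, and put $I=[t,(1+\delta)t]$ and $v=-p((1+2\delta)t)$. We claim that $\PP(L_{k+1}\leq v\text{ on }I)\to0$.

Suppose that $L_{k+1}\leq v$ on $I$ and that $L_1\leq-p+\varepsilon t^2$ at both ends of $I$. Raise the floor to $v$, and raise the endpoints of the $j$-th curve to $-p+\varepsilon t^2+(k-j)t$ for $j\leq k$. Independent bridges with these endpoints satisfy all the constraints with probability tending to $1$. By Lemma \ref{tba}, with conditional probability tending to $1$, the value of $L_1+p$ at the midpoint of $I$ is at most
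\[
-2^{-5/2}\delta^2t^2+\varepsilon t^2+kt.
\]
For small $\varepsilon$, this event has vanishing probability by \eqref{eab}. The claim follows.

Apply the claim at $t$ and at $t/(1+\delta)$. With probability tending to $1$, there are a first time in $[t/(1+\delta),t]$ and a last time in $I$ at which $L_{k+1}\geq v$. Resample the top $k+1$ curves between these two times. Remove their floor, and lower the endpoints of the $j$-th curve to $v-jt$. This shows that $L_{k+1}(t)\geq v-(k+2)t$ with probability tending to $1$. Since $\delta$ is arbitrary, (a) follows.

(b) Let $\varepsilon<1/2$. Let $\ell$ be the affine function with
\[
\ell(t/2)=-(1+\varepsilon)p(t/2),\qquad\ell(t)=-(1-\varepsilon)p(t).
\]
Its slope tends to $-\infty$ as $t\to\infty$. For $t'>t$, suppose that $L_1(t/2)\geq\ell(t/2)$ and that $L_1\geq\ell$ somewhere on $[t,t']$. Resample $L_1$ between $t/2$ and the last such time. It dominates a free bridge, so $L_1(t)\geq\ell(t)$ with conditional probability at least $1/2$. Letting $t'\to\infty$, we get
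\[
\PP\big(L_1(s)\geq\ell(s)\text{ for some }s\geq t\big)\leq\PP\big(L_1(t/2)<\ell(t/2)\big)+2\,\PP\big(L_1(t)\geq\ell(t)\big),
\]
which tends to $0$. Outside this event, $R(t)-\ell(t)$ is at most the supremum of a Brownian motion with large negative drift. This proves the limit. The event $\{R(t)<\infty\}$ does not depend on $t$, so it has probability $1$.
\end{proof}

For a family of curves $x$ on $[0,\infty)$, define
\[
e_k(x)=\sup_{t\in\mathbb{Q},\,t\geq0}\frac{|x_k(t)+p(t)+\gamma k^{2/3}|}{1+k^{-2/3}t^2}.
\]

\begin{thm}\label{tde}
There is a real random variable $\fc$ such that $e_k(L-\fc)\to0$ almost surely as $k\to\infty$.
\end{thm}

The proof has four steps. We replace $L$ by free boundary ensembles with nearly the same boundary data, and we unfold pairs of them. Theorem \ref{taa} identifies the limit of the unfolded ensembles. We then pass from pairs to a single copy, and finally return to $L$.

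\begin{proof}
\textit{Step 1: free boundary ensembles.} For a large even $N$, take $n=T=N$, $a=(L_i(N))_{i\leq N}$ and $f=L_{N+1}$. Given $(a,f)$, let $V^{N,1},V^{N,2},V^{N,3}$ be independent with law $\G^0_{(a_5,\ldots,a_N),f}$. Average Proposition \ref{tcb} over $(a,f)$. For the unconditional law $V^N$ of any one of the three copies, we obtain on $[0,N]$
\begin{equation}\label{eda}
\begin{gathered}
(V^N_{i+1})_{i\leq N-5}\preceq(L_i)_{i\leq N-5},\qquad(L_{i+9})_{i\leq N-9}\preceq(V^N_i)_{i\leq N-9},\\
V_1^N\preceq R.
\end{gathered}
\end{equation}
In particular, each $V^N_i(t)$ is tight. For each pair $j<l$, Proposition \ref{tbe} gives an ensemble $Y^{N,jl}$ coupled with $V^{N,j}$ and $V^{N,l}$. We sample all three of these ensembles on one space from their conditional laws.

\textit{Step 2: the unfolded limit.} Let $Y^N$ be any one of the three. Parts (b) and (c) of Proposition \ref{tbe}, together with \eqref{eda}, give for large $N$
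\begin{equation}\label{edb}
\begin{aligned}
\PP(Y_1^N(\pm t)>v)&\leq2\,\PP(R(t)>v),\\
\PP(Y^N_i(\pm t)\leq v)^2&\leq\PP(L_{2i+10}(t)\leq v).
\end{aligned}
\end{equation}
So Lemma \ref{tdb} applies. Pass to a subsequence along which the three ensembles $Y^{N,jl}$ and all the variables $V^{N,j}_i(t)$, for rational $t\geq0$, converge jointly in law. Call the limits $Y^{jl}$ and $V^j$.

Each $Y=Y^{jl}$ has the Brownian Gibbs property. By \eqref{edb} and Lemma \ref{tdd}, we have $Y_1(t)/p(t)\to-1$ in probability as $|t|\to\infty$. Theorem \ref{taa} shows that $Y$ has the law of $S+\fl t+\fc$.

By Proposition \ref{tbe}(d) and the portmanteau theorem,
\[
\PP(Y_2(\pm t)>v)^2\leq\PP\big(Y_1(t)\geq v,\ Y_1(-t)\geq v\big).
\]
Take $v=-p(t)+\varepsilon t$ and let $t\to\infty$. The right side tends to $0$, because the linear terms cancel in $Y_1(t)+Y_1(-t)$. The lower limit of the left side is at least $\PP(\pm\fl>\varepsilon)^2$. Hence $\fl=0$. We may therefore write $Y^{jl}=S^{jl}+c_{jl}$, where $S^{jl}$ has the law of $S$ and $c_{jl}$ is a random constant.

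\textit{Step 3: from pairs to a single copy.} Fix a rational $t\geq0$. Let $u_1\geq u_2\geq\cdots$ list the points of $V^{N,j}(t)$ and $V^{N,l}(t)$. Let $\hat u_1\geq\hat u_2\geq\cdots$ list those of $Y^{N,jl}(t)$ and $Y^{N,jl}(-t)$. Proposition \ref{tbe}(b) says that $u_{i+2}\leq\hat u_i\leq u_i$. These inequalities are closed, so (b) also holds for the limits.

Put $v=-p(t)-u$ and $\Lambda=1+t+|u|$. By Lemma \ref{tdc}, almost surely
\[
h_{V^j}(t,v)+h_{V^l}(t,v)=2H(u+c_{jl})+O(\Lambda^{1/4}),
\]
uniformly in rational $t\geq0$ and $u\in\R$. Add the equations for the pairs $12$ and $13$, and subtract the one for $23$. Second differences of $H$ with fixed steps are bounded. So, with $c=c_{12}+c_{13}-c_{23}$,
\begin{equation}\label{edc}
h_{V^1}(t,-p(t)-u)=H(u+c)+O(\Lambda^{1/4}).
\end{equation}

Suppose first that $t\leq k$, and take $u=\gamma k^{2/3}-c\pm\varepsilon$. Then $H(u+c)-k$ has order $\pm\varepsilon k^{1/3}$, whereas the error in \eqref{edc} is $O(k^{1/4})$. Hence, for all large $k$,
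\[
|V^1_k(t)+p(t)+\gamma k^{2/3}-c|\leq\varepsilon\qquad(t\leq k).
\]
Suppose next that $t\geq k$. For large $k$, \eqref{edc} with $u=t$ gives $V^1_k(t)>-p(t)-t$. On the other hand, (b) and Lemma \ref{tdc} give
\[
V_k^1(t)\leq V^1_3(t)\leq\max\big(Y^{12}_1(t),Y^{12}_1(-t)\big)\leq-p(t)+O(t).
\]
In this range $t\leq k^{-1/3}\cdot k^{-2/3}t^2$. The two cases together show that $e_k(V^1-c)\to0$ almost surely. In particular, $c$ equals $c(V^1)$, where $c(V)=\lim_k(V_k(0)+\gamma k^{2/3})$.

\textit{Step 4: return to $L$.} The first two relations in \eqref{eda} pass to the limit. Thus $L$ can be coupled with two copies $V^-,V^+$ of $V^1$ so that
\[
V^-_{k+1}(t)\leq L_k(t)\leq V^+_{k-9}(t)
\]
for all $k\geq10$ and all rational $t\geq0$. Since $(k+1)^{2/3}-k^{2/3}\to0$, this gives $c(V^-)\leq c(V^+)$. These two variables have the same law, so they are almost surely equal. Their common value is the required $\fc$.
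\end{proof}

\section{Proof and applications of Theorem \ref{tac}}\label{section5}

It remains to show that the position of the deep curves determines the law. We compare one ensemble with a slightly dilated copy of the other. Comparisons with rescaled ensembles also play a role in \cite{AH}. The new point here is that a dilation changes $\kappa$.

\begin{prop}\label{tea}
Let $L$ and $\widetilde L$ be $\kappa$-Gibbs line ensembles that satisfy \eqref{eab}. If $e_k(L)\to0$ and $e_k(\widetilde L)\to0$ almost surely, then $L$ and $\widetilde L$ have the same law.
\end{prop}
\begin{proof}
Take the two ensembles independent. Let $F$ be a continuous increasing function of finitely many values $x_i(t)$, with $0\leq F\leq1$. Such functions determine the law, so by symmetry it suffices to prove $\E F(L)\leq\E F(\widetilde L)$.

Fix $\varepsilon\in(0,1)$. For a large even $n$, put $k=n+1$, $s=1+\varepsilon k^{-2/3}$ and
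\[
L^*(t)=s\widetilde L(t/s^2)+(\gamma+1)\varepsilon.
\]
By Brownian scaling, $L^*$ is $(\kappa/s)$-Gibbs. For large $k$ we have $(1-s^{-3})p(t)\geq\varepsilon k^{-2/3}t^2$, and therefore
\[
L^*_k(t)-L_k(t)\geq\big(\varepsilon-2e_k(\widetilde L)-e_k(L)\big)(1+k^{-2/3}t^2)\qquad(t\geq0).
\]
So $L^*_k\geq L_k$ on $[0,\infty)$ with probability tending to $1$ as $n\to\infty$. For fixed $n$, Lemma \ref{tdd}(a) gives $L^*_n(T)/p(T)\to-s^{-3}>-1$ in probability. Hence $\PP(L_n^*(T)>L_1(T))\to1$ as $T\to\infty$.

Let $D$ and $D^*$ be the data $(a,f)$ of $L$ and $L^*$ for the top $n$ curves on $[0,T]$. We have shown that $\PP(D\leq D^*)\to1$ when first $T\to\infty$ and then $n\to\infty$. If $\kappa\in\{0,\infty\}$, then $\kappa/s=\kappa$, and Lemma \ref{tba} gives
\[
\E F(L)\leq\E F(L^*)+o(1).
\]

Otherwise we first change one of the two parameters. Of the ensembles $L$ and $L^*$, let $M$ be the one with the smaller parameter. Raising its parameter to the larger one multiplies its conditional law by $e^{-\delta\alt(x(0))}$, up to normalization, where $\delta=|\kappa|(1-1/s)\leq|\kappa|\varepsilon k^{-2/3}$. Since $n$ is even,
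\[
0\leq\alt(x(0))\leq x_1(0)-f(0).
\]
Reweighting a probability measure by a function $\rho$ with values in $[0,1]$ changes it by at most $1-\E\rho$ in total variation. The expected change is thus at most
\[
\E\min\big(1,\ \delta(M_1(0)-M_k(0))\big)\leq|\kappa|\gamma\varepsilon+o(1).
\]
The parameters now agree, so Lemma \ref{tba} applies.

In every case, letting $T\to\infty$ and then $n\to\infty$ gives
\[
\E F(L)\leq\E F\big(\widetilde L+(\gamma+1)\varepsilon\big)+O(\varepsilon).
\]
Now let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tac}]
The limit $\fc$ exists by Theorem \ref{tde}. It is measurable with respect to the tail $\sigma$-field $\mathcal T=\bigcap_{n,T}\mathcal F_{n,T}$.

Let $E\in\mathcal T$ have positive probability. The measures $\G^\kappa_{a,f}$ commute with vertical shifts, so $L-\fc$ is $\kappa$-Gibbs under $\PP(\,\cdot\mid E)$. It also satisfies \eqref{eab}, and $e_k(L-\fc)\to0$. By Proposition \ref{tea}, its law depends neither on $E$ nor on $L$. Thus $L-\fc$ is independent of $\mathcal T$, and hence of $\fc$, and its law depends only on $\kappa$.

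By Theorem \ref{tab}, this conclusion applies to $S^\kappa$. Write $S^\kappa=L^\circ+\mathfrak d$, where $L^\circ$ has the law just found and $\mathfrak d$ is independent of it. Along a sequence $t\to\infty$, the pair $((L^\circ_i(t)+p(t))_i,\mathfrak d)$ converges in law to an independent pair $(\zeta,\mathfrak d)$ such that $\zeta+\mathfrak d$ has the law of $S(0)$. Lemma \ref{tdc} gives $S_k(0)+\gamma k^{2/3}\to0$, so
\[
\mathfrak d=-\lim_{k\to\infty}(\zeta_k+\gamma k^{2/3}).
\]
Thus $\mathfrak d$ is both a function of $\zeta$ and independent of $\zeta$, and so it is constant. The last assertion follows with $\fc'=\fc-\mathfrak d$.
\end{proof}

The first application is a zero-one law.

\begin{cor}\label{teb}
For every $\kappa\in(-\infty,\infty]$, the tail $\sigma$-field $\mathcal T$ of $S^\kappa$ is trivial.
\end{cor}
\begin{proof}
We showed that $S^\kappa-\mathfrak d$ is independent of $\mathcal T$ and that $\mathfrak d$ is constant. So $\mathcal T$ is independent of itself.
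\end{proof}

The second application concerns scaling limits such as those in \cite{DS}. We state it as a general criterion and do not verify its hypotheses for particular models here.

\begin{cor}\label{tec}
Let $(L^N)$ be a tight sequence of line ensembles on $[0,\infty)$. Suppose that all its subsequential limits are $\kappa$-Gibbs and satisfy \eqref{eab}. If $L_1^N(t_0)$ converges in law to $S^\kappa_1(t_0)$ for a single $t_0\geq0$, then $L^N$ converges in law to $S^\kappa$.
\end{cor}
\begin{proof}
By Theor \ref{tac}, any subsequential limit has the law of $S^\kappa+\fc'$ with $\fc'$ independent of $S^\kappa$. By hypothesis, $S_1^\kappa(t_0)+\fc'$ has the law of $S^\kappa_1(t_0)$. The characteristic function of $\fc'$ therefore equals $1$ near the origin, which forces $\fc'=0$.
\end{proof}

\end{document}
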